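# Polynomial equidistribution for translation surfaces, and a power saving for every rational triangle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Eskin–Mirzakhani–Mohammadi equidistribution theorem with a polynomial error term and without time averaging, in every orbit closure. The expanding circles through a surface equidistribute exponentially fast if and only if its periods satisfy an explicit Diophantine condition. The condition holds whenever the periods are algebraic. In particular, every triangle whose angles are rational multiples of π has $cL^2+O(L^{2-\kappa})$ families of periodic billiard trajectories of length at most $L$.

## 1. Introduction

Let $G=\mathrm{SL}_2(\mathbb R)$, $K=\mathrm{SO}(2)=\{r_\theta\}$, $a_t=\mathrm{diag}(e^t,e^{-t})$ and $u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix}$.

Marchese [Mar] proved a Khinchin dichotomy for almost every translation surface, and asked what holds on *every* circle $\{r_\theta x\}$. This is the case that matters for billiards. The dichotomy was extended to every circle in [MTW]. The underlying problem is to determine how fast the circles $\{a_tr_\theta x\}$ equidistribute. This in turn governs the number $\mathsf N(x,L)$ of oriented saddle connections, or of oriented cylinders, of length at most $L$.

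The best previous results that I know are these.

* Masur [Mas] proved $\mathsf N(x,L)\asymp L^2$ for every $x$.
* Eskin, Mirzakhani and Mohammadi [EM, EMM] proved equidistribution and quadratic asymptotics for every $x$ after a Cesàro average in $t$. Forni [Fo2] obtained convergence along a set of times of density one. Solan [So] has announced convergence along all times. None of these statements includes a rate.
* Nevo, Rühr and Weiss [NRW] proved a power saving for *almost every* surface in each orbit closure. This covers Veech surfaces, but does not apply to a prescribed non-Veech surface.
* Polynomial rates are known in homogeneous cases such as marked tori [St]. Towards the general case, Sanchez [Sa] treated measures assumed to have large dimension, and Tang [Ta] proved effective density in $\mathcal H(2)$ for surfaces near certain Teichmüller curves.

### Setting

We work in a finite manifold cover of a stratum of area-one surfaces, with labelled singularities. Marked points are allowed, since a branched cover turns them into zeros. Let $M$ be an affine invariant submanifold, regarded as the manifold of which it is the immersed image. Let $\mu_M$ be its affine probability measure.

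The cone over $M$ is modelled on $E\otimes\mathbb R^2$, where $E\subset H^1(X,\Sigma;\mathbb R)$ is a local system. Its field of definition is a number field $\mathbf k$. Write $[y]\in E_y\otimes\mathbb R^2$ for the periods of $y=(X,\omega)$, and $p$ for the projection to absolute cohomology. Put
$$T_y=\langle \operatorname{Re}\omega,\operatorname{Im}\omega\rangle,\qquad R=E\cap\ker p,\qquad V_0=(pT)^\perp\subset pE .$$
The local system $R$ is trivial. The *rank* of $M$ is $\frac12\dim pE$.

We define a local system $U$, a $G$-invariant splitting $U=U^0\oplus U^+$, and $G$-invariant sections $\zeta$ of $U^0$.

* In rank $\ge2$, let $U=\wedge^2_0\,pE$ be the primitive part of the exterior square. Let $\zeta(y)$ be the primitive part of $p(\operatorname{Re}\omega)\wedge p(\operatorname{Im}\omega)$. Put $U^0=\mathbb R\zeta$ and $U^+=(pT\otimes V_0)\oplus\wedge_0^2V_0$.
* In rank one, put $U=E^*$, $U^0=\operatorname{Ann}T\cong R^*$ and $U^+=\operatorname{Ann}R$. Here $\zeta$ denotes the section given by any unit vector of $R^*$.

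Give $U^0$ the norm with $|\zeta|=1$, and give $U^+$ the norm induced by the Avila–Gouëzel–Yoccoz (AGY) norm [AGY]. If $\mathbf k=\mathbb Q$, then $U$ has an integer lattice $U_{\mathbb Z}$, and we set
$$\Delta_Q(y)=\min\Big(\{1\}\cup\{|w^+| : 0\neq w\in U_{\mathbb Z,y},\ |w^0|\le Q\}\Big).$$
This measures how close $y$ is to loci, such as loci of torus covers or of eigenforms, of complexity at most $Q$. If $\mathbf k\ne\mathbb Q$, set $\Delta_Q\equiv1$.

For a function $\varphi$ on $M$, let $\|\varphi\|$ be its supremum norm plus its Lipschitz constant in the AGY metric.

### Results

**Theorem A.** *There are $\kappa,C>0$ and a function $f:M\to[1,\infty]$, locally bounded outside finitely many proper affine invariant submanifolds, with the following property. Let $x\in M$, $Q\ge2$ and*
$$t\ge C\log\frac{Q\,f(x)}{\Delta_Q(x)} .$$
*Then for every interval $I\subset[0,2\pi]$ and every $\varphi$ with $\int\varphi\,d\mu_M=0$,*
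$$\Big|\int_I\varphi(a_tr_\theta x)\,d\theta\Big|+\Big|\int_0^1\varphi(a_tu_sx)\,ds\Big|\le CQ^{-\kappa}\|\varphi\| .$$

The function $f$ is a finite sum of powers of the Margulis functions of [EMM].

Now take $M=\overline{Gx}$. Call $x$ *Diophantine* if $\Delta_Q(x)\ge cQ^{-A}$ for some $c,A>0$ and all $Q\geq 1$.

**Theorem B.** *The integrals in Theorem A tend to zero for every $x$. They are $O(e^{-\kappa t}\|\varphi\|)$ for some $\kappa>0$ if and only if $x$ is Diophantine. The following surfaces are Diophantine:*

1. *every surface whose periods are algebraic, up to the action of $\mathrm{GL}_2^+(\mathbb R)$;*
2. *every surface whose orbit closure has $\mathbf k\neq\mathbb Q$;*
3. *almost every surface in every orbit closure.*

**Theorem C.** *If $x$ is Diophantine, then $\mathsf N(x,L)=cL^2+O(L^{2-\kappa})$ for some $c,\kappa>0$. The same estimate holds for generalized diagonals, and for families of periodic trajectories, in every rational polygon with algebraic side ratios. In particular it holds in every rational triangle.*

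The constants are not explicit, because the proof uses [EM] and compactness arguments. Solan's result is not used.

### Method

The scheme is that of Bourgain–Furman–Lindenstrauss–Mozes [BFLM] and Lindenstrauss–Mohammadi–Wang [LMW]: obtain positive dimension, raise it to full dimension, and apply a spectral gap. The slicing of boxes by submodularity, and the use of generic sums and intersections of subspaces, follow ideas of Bénard and He [BH1, BH2].

Two further difficulties arise here. First, the transversal cocycle is not semisimple, and absolute periods do not define a factor of the dynamics. We therefore measure absolute and relative periods at different scales (§§3, 6). Second, we need a closing lemma. We reduce it to linear algebra (§5) by proving that a random walk on an expanding flat bundle has exponentially small atoms (§4).

## 2. Preliminaries

The letters $c,C$ denote positive constants that may change from line to line. Put
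$$V=E\cap p^{-1}V_0,\qquad W=V\otimes\mathbb R^2,\qquad W_0=V_0\otimes\mathbb R^2,\qquad W_R=R\otimes\mathbb R^2,$$
and let $D=\dim W_0$ and $r=\dim R$. The group $G$ acts on local systems by parallel transport, and on the factor $\mathbb R^2$ linearly.

Let $\mu$ be normalized Haar measure on a norm ball in $G$, with the radius chosen so that the Lyapunov exponent on $\mathbb R^2$ is $1$. Let $g_n$ be the random walk with step law $\mu$.

### 2.1 Results used

**(A)** ([EM]; [EMM, Propositions 2.13 and 2.16].) The proper affine invariant submanifolds of $M$ are exhausted by finite unions $\emptyset=\mathcal N_1\subset\mathcal N_2\subset\cdots$. A $\mu$-stationary probability on $M$ that gives no mass to any $\mathcal N_j$ equals $\mu_M$.

There are $K$-invariant functions $1\le f_1\le f_2\le\cdots$ such that $f_j$ is locally bounded on $M\setminus\mathcal N_j$, has relatively compact sublevel sets there, and satisfies
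$$f_j(gy)\le C_j\|g\|f_j(y),\qquad \int f_j(a_tr_\theta y)\,d\theta\le C_j\big(e^{-c_jt}f_j(y)+1\big).\tag{2.1}$$
To get this form, take sums of small powers of the functions of [EMM], and iterate their inequality using (2.3) below. The analogous bound for $\mathbb E f_j(g_ny)$ follows.

**(B)** ([EFW, Theorem 1.2].) The algebraic hull on $E=T\oplus V$ is $\mathrm{SL}(T)\times(\mathrm{Sp}(V_0)\ltimes\operatorname{Hom}(V_0,R))$. On a nontrivial Galois conjugate $E^\iota$ it is $\mathrm{Sp}(pE^\iota)\ltimes\operatorname{Hom}(pE^\iota,R^\iota)$. Measurable invariant subbundles of tensor constructions are therefore subrepresentations of these groups. Note that $T\cong\mathbb R^2$.

**(C)** ([Fi], [Fo1].) The field $\mathbf k$ is totally real. The Hodge norm is compatible with the symplectic forms on $V_0$ and $pE^\iota$, and $g$ distorts it by at most $\|g\|$. The Lyapunov exponents on $V_0$ lie in $(-1,1)$.

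**(D)** ([AG], [Ra].) If $\int\varphi\,d\mu_M=0$, then $|\langle\varphi\circ g,\varphi\rangle|\le C\|g\|^{-c}\|\varphi\|^2$.

**(E)** (Bourgain [Bo]; see [He, Theorem 1].) Let $D\geq2$, $0<b<D$ and $\kappa>0$. There is $\epsilon>0$ such that the following holds for small $\delta$. Let $A$ be a set of at least $\delta^{-b+\epsilon}$ grid $\delta$-cubes in $[0,1]^D$, and let $\xi$ be a random unit vector. Suppose that for every $\rho\ge\delta$:

* each $\rho$-ball meets at most $\delta^{-\epsilon}\rho^\kappa|A|$ cubes of $A$;
* $\mathbb P(|\langle\xi,v\rangle|\le\rho)\le\delta^{-\epsilon}\rho^\kappa$ for each unit vector $v$.

Then, with probability at least $1-\delta^\epsilon$, every $A'\subset A$ with $|A'|\ge\delta^\epsilon|A|$ has a projection $\langle\xi,A'\rangle$ that meets at least $\delta^{-b/D-\epsilon}$ grid $\delta$-intervals.

### 2.2 Charts and cells

A continuous norm on a $G$-bundle is *moderate* if each $g$ distorts it by at most $C\|g\|^C$. The AGY and Hodge norms are moderate.

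By (2.1), every $y$ is moved into a fixed compact set by some $g$ with $\|g\|\le Cf_1(y)^C$. So equivariant estimates that hold on compact sets hold on $\{f_1\le H\}$, $H\geq2$, with a loss $H^C$. In particular, moderate norms agree there up to a factor $H^C$. Each fibre of $E$ or $U$ over this set has a $\mathbf k$-rational basis, transported from a fixed finite list, which has distortion at most $H^C$, as do its Galois conjugates.

For small $v\in W_y$, let $y\oplus v$ be the area-one rescaling of the surface with periods $[y]+v$. Put $\Phi_y(h,v)=h(y\oplus v)$. Then
$$g\,\Phi_y(h,v)=\Phi_{gy}(ghg^{-1},gv).$$
Let $G_\rho$ be the $\rho$-ball about the identity. The *chart at $y$* is $\Phi_y(G_\rho\times\{|v|<\rho\})$ with $\rho=cf_1(y)^{-C}$. We choose the constants so that $\Phi_y$ is an embedding even at radius $\sqrt\rho$, with distortion polynomial in $f_1(y)$. Within a chart we identify the fibres of local systems. The set $\{f_1\le H\}$ is covered by $H^C$ charts.

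For a large parameter $N$ and $m=(m_1,m_2)$ with $m_1\ge m_2>0$, define
$$O_y(m)=\{v\in W_y:\ |pv|\le e^{-m_1N},\ |v|\le e^{-m_2N}\},\qquad \mathcal C(y;m)=\Phi_y\big(G_{e^{-m_1N}}\times O_y(m)\big).$$
We call $\mathcal C(y;m)$ a *cell*.

In a chart, the periods are a bi-Lipschitz function of $(h,v)$, and the absolute periods are a bi-Lipschitz function of $(h,pv)$. Hence $\mathcal C(y;m)$ is comparable to the set of nearby surfaces whose absolute periods are within $e^{-m_1N}$, and whose periods are within $e^{-m_2N}$, of those of $y$. Here "comparable" means that each set contains the other after its radii are multiplied by $H^C$. Consequently, for $y=\Phi_{y_0}(h_0,z)$,
$$\mathcal C(y;m)\ \text{ is comparable to }\ \Phi_{y_0}\big(G_{e^{-m_1N}}h_0\times(z+O_{y_0}(m))\big).\tag{2.2}$$

### 2.3 Walks and circles

Let $S_t$ be the $K$-bi-invariant probability on $Ka_tK$. Let $\sigma$ be the probability on $G$ with density proportional to $\|h\|^{-4}$. Bounded translations change $\sigma$ by bounded factors. All $K$-bi-invariant measures are symmetric, and they commute under convolution.

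Writing $r_\vartheta$ as a lower triangular matrix times an upper unipotent one gives, for $s,t\ge0$ and $|\vartheta|\le1$,
$$a_tr_\vartheta a_s=b\,a_{t+s}r_{\vartheta'},\quad\text{with $b$ and $a_sr_{\vartheta'}a_{-s}$ bounded.}\tag{2.3}$$
The walk has bounded steps and positive speed. So for each $t\ge1$ there is $n\in[t/C,Ct]$ with
$$\mathbb P(t\le\log\|g_n\|\le t+C)\ge 1/(Ct).\tag{2.4}$$
It follows that
$$\sigma*S_{t+s}\le C\,\sigma*S_t*S_s,\qquad \sigma*S_t\le Ct\,\sigma*\mu^{*n}.\tag{2.5}$$

**Lemma 2.1** (cf. [BF]). *The Lyapunov spectra on $V_0$ and on $pE^\iota$ are simple. By symplectic symmetry, they do not contain $0$.*

*Proof.* Take the bundle $\mathcal L$ associated with an irreducible representation of the symplectic group with regular highest weight. It suffices to show that its top exponent has multiplicity $d=1$.

By [EMat, §1], the top Oseledets space of the two-sided walk carries an invariant conformal structure. Viewed on the quotient by the slower spaces, this structure depends only on $y$ and the future. Viewed on the subspace, it depends only on $y$ and the past. We obtain semidefinite tensors $q\in\operatorname{Sym}^2\mathcal L_y^*$ and $q^*\in\operatorname{Sym}^2\mathcal L_y$, defined up to scale, such that
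$$(\operatorname{tr}q^*q)^2=d\operatorname{tr}\big((q^*q)^2\big).$$
Given $y$, the past and the future are independent. So this identity holds on the product of the Zariski closures of the two essential ranges. These closures are $G$-equivariant, hence invariant under the symplectic group by (B). Applying powers of a regular diagonal element shows that they contain rank-one tensors with $\operatorname{tr}q^*q\ne0$. Thus $d=1$. ∎

**Lemma 2.2.** *Consider a bundle with a moderate norm, all of whose nonzero measurable invariant subbundles have the same top exponent $\chi$. For each $\epsilon>0$ there are $j,c,C$ such that, for every $y$ and every unit vector $v$ at $y$,*
$$\mathbb P\big(\big|\log|g_nv|-\chi n\big|>\epsilon n\big)\le Cf_j(y)e^{-cn}.$$

*Proof.* The function $\psi(y,v)=\mathbb E\log(|g_1v|/|v|)$ is bounded and continuous on the projectivized bundle.

Every ergodic stationary measure over $\mu_M$ gives $\psi$ the integral $\chi$, by the Furstenberg–Kifer argument. Indeed, if the integral were $\chi'<\chi$, the vectors that almost surely grow at rate at most $\chi'$ would form a nonzero invariant subbundle with top exponent at most $\chi'$.

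It follows that there is $j$ such that $|\mathbb E\log|g_Lv|-\chi L|\le\epsilon L$ whenever $L\ge jf_j(y)$. Otherwise take a counterexample for each $j$, and form the Cesàro averages of the corresponding walks. By (2.1), each $f_i$ has bounded integral along this sequence. By (A), a limit is a stationary probability over $\mu_M$, which contradicts the previous paragraph.

Write $f=f_j$, and cut time into blocks of length $L\geq j\Lambda$. We always have $\mathbb E f(g_Ly)\le C_1f(y)$, with $C_1$ independent of $L$. On $\{f>\Lambda\}$ we have $\mathbb E f(g_Ly)\le\beta f(y)$, where $\beta\to0$ as $\Lambda\to\infty$. Let $J_k$ count those of the first $k$ blocks that start in $\{f>\Lambda\}$. Then $f(g_{kL}y)\beta^{-J_k}C_1^{-k}$ is a supermartingale, so
$$\mathbb P(J_k\ge\epsilon k)\le f(y)(C_1\beta^\epsilon)^k .$$
Fix $\Lambda$ and $L$ so that $C_1\beta^\epsilon<1$. Each block changes $\log|g_nv|$ by $O(L)$. Azuma's inequality now gives the lemma, with $O(\epsilon)$ in place of $\epsilon$. ∎

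By (B), Lemma 2.2 applies to the bundles given by irreducible representations of the hulls. It also applies to $(E^\iota)^*$ and, in rank $\ge2$, to $W^*$. In these two cases every nonzero subrepresentation contains $(pE^\iota)^*$, respectively $W_0^*$, and that subbundle carries the top exponent.

Call a bundle *expanding* if, for some $j,c,C$ and all $w\neq0$,
$$\mathbb P(|g_nw|\le e^{cn}|w|)\le Cf_j(y)e^{-cn}.\tag{2.6}$$
By (2.4), a bound of the same form then holds for $a_tr_\theta$ with $\theta$ uniform. By Lemmas 2.1 and 2.2, *the bundle $U^+$ and every nontrivial Galois conjugate $U^\iota$ are expanding.*

**Lemma 2.3 (avoidance).** *There are $j,C$ such that, if $Q\geq 2$ and $t\ge C\log(Qf_j(x)/\Delta_Q(x))$, then*
$$(S_t*\delta_x)\{\Delta_Q<Q^{-C}\}\le C/Q.$$

*Proof.* We may assume $\mathbf k=\mathbb Q$. Let $\Omega_n(y)$ be the set of $\theta$ for which some integer vector $w$ at $y$ satisfies
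$$|w^0|\le Q,\qquad 0<|w^+|\le C,\qquad |a_nr_\theta w^+|\le Ce^{cn}|w^+| .$$
There are at most $(Qf_1(y))^C$ candidates $w$. Apply (2.6) and a union bound, and then use $\min(1,s)\le s^{1/C}$. This gives $|\Omega_n(y)|\le CQf_j(y)e^{-c'n}$.

Suppose $w$ witnesses $\Delta_Q(a_tr_\theta x)<\delta$. Follow $w$ back along the geodesic; $|w^0|$ stays constant. If $|w^+|<1$ at time $0$, then $\theta\in\Omega_t(x)$, because $\Delta_Q(x)\ge e^{-ct}$.

Otherwise $|w^+|\asymp1$ at time $t-n$, for some integer $n\ge c\log(1/\delta)$. By (2.3) and (2.1), for a given $n$ this has probability at most
$$C\int|\Omega_n(a_{t-n}r_\theta x)|\,d\theta\le CQe^{-c'n}\big(1+e^{-c(t-n)}f_j(x)\big).$$
The total probability is at most $CQ(\delta^c+f_j(x)e^{-ct})$. Take $\delta=Q^{-C}$. ∎

## 3. Random boxes

### Conventions

In §§3–6, objects are sequences indexed by the positive integers, and $N\to\infty$ is one such sequence. Limits are taken along a fixed nonprincipal ultrafilter. Constants and scale parameters $m$ do not vary with the index.

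An event is *negligible* if its probability is at most $e^{-cN}$ for some $c>0$. Otherwise its probability is $e^{-o(N)}$, and we call it *substantial*. We say that $X\le Y+o(1)$ holds *generically* if $\{X>Y+\epsilon\}$ is negligible for each $\epsilon>0$. By diagonalization, a substantial event has a substantial subevent on which countably many given generic statements all hold, with uniform errors.

A point $y$ is *tame* if $f_j(y)=e^{o(N)}$ for every $j$. For symmetric convex bodies, $B\approx B'$ means that each lies in $e^{o(N)}$ times the other.

In this section $y$ is tame, $W=W_y$ and $O=O_y$. Let $\lambda$ be a finite measure on $W$, and let $z$ have law $\lambda/|\lambda|$. Let $g$ be independent of $z$, with law $\mu^{*\lfloor N\rfloor}$. We also use independent copies of $g$. Generically $gy$ is tame. Put
$$i(B)=-\tfrac1N\log\lambda(z+B),\qquad B_g=g^{-1}O_{gy}(m).$$

**Lemma 3.1.** *For bodies $B,B'$ independent of $z$, the following hold generically.*

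1. *If $B\subset B'$, then $i(B')\le i(B)\le i(B')+\frac1N\log\frac{\operatorname{vol}B'}{\operatorname{vol}B}+o(1)$.*
2. *$i(B)+i(B')\ge i(B\cap B')+i(B+B')-o(1)$.*

*Proof.* If $J$ translates of $\frac12B$ cover $B'$, then Fubini's theorem gives
$$\int\frac{\lambda(z+B')}{\lambda(z+B)}\,d\lambda(z)\le J|\lambda| .$$
Markov's inequality proves (1). The same argument shows that $i(B)$ generically changes by $o(1)$ if $B$ is replaced by a body $\approx B$, or if $z+B$ is replaced by the atom of $z$ in a partition of comparable shape.

For (2), approximate both bodies by ellipsoids and diagonalize them simultaneously. We may then use partitions into dyadic rectangles. Let $P,P',S$ be the atoms of $z$ corresponding to $B,B',B+B'$. Then
$$\int\frac{\lambda(P)\lambda(P')}{\lambda(P\cap P')\lambda(S)}\,d\lambda\le\sum_S\sum_{P,P'\subset S}\frac{\lambda(P)\lambda(P')}{\lambda(S)}=|\lambda| .$$
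Apply Markov's inequality again. ∎

On $\mathbb R^2$, the singular values of $g$ are generically $e^{\pm N+o(N)}$, and the contracted line is uniformly distributed.

In rank $\ge2$, let $\chi_1>\dots>\chi_D$ be the exponents on $W_0$. They are the sums of $\pm1$ with the exponents on $V_0$. By Lemma 2.1 and (C), they are distinct, $1<\chi_1<2$, and the positive ones are those involving $+1$.

Let $L_k(g)\subset W_0$ be the span of the $D-k$ least expanded singular directions of $g$, in the Hodge norm. An *expression* is a subspace formed from finitely many independent copies of $L_k(g)$ by sums and intersections.

**Lemma 3.2.** *Suppose the rank is at least $2$, and put $\gamma=\chi_1-\chi_2$.*

1. *Generically the singular values of $g$ on $W_0$ are $e^{(\chi_k+o(1))N}$.*
2. *Generically an expression has its Zariski-generic dimension, and the nonzero principal angles between two given expressions are $e^{-o(N)}$.*
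3. *There is $\kappa>0$, depending only on $M$, such that the unit normal $\xi$ to $L_1(g)$ satisfies $\mathbb P(|\langle\xi,v\rangle|\le\rho)\le e^{o(N)}\rho^\kappa$ for all unit $v$ and all $\rho\ge e^{-\gamma N}$.*

*Proof.* In orthonormal symplectic frames, $g$ gives an element of $\mathbf H=\mathrm{Sp}(V_0)\times \mathrm{SL}_2$. Let $k'ak$ be its Cartan decomposition. Part (1) is Lemma 2.2 for the fundamental representations.

For (2), let $\varrho$ be an irreducible representation with regular highest weight and unit highest weight vector $v_+$. The functional $\ell_g(v)=\langle\varrho(k)v,v_+\rangle$ represents a point of the flag variety $\mathcal F$ of $\mathbf H$. Each $L_k(g)$ is an equivariant algebraic function of that point.

By Lemma 2.2 a given unit vector $v$ grows at the top rate, while all weights other than the highest grow more slowly. Hence $|\ell_g(v)|\ge e^{-o(N)}$ generically, uniformly in $v$. By induction on $n$, the same holds for the tensor product of $n$ independent copies of $\ell_g$, evaluated on any unit tensor.

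Every proper Zariski closed subset of $\mathcal F^n$ lies in the zero set of such a function, for a suitable $\varrho$. So the flags generically stay at distance $e^{-o(N)}$ from it. On a Zariski open set, the expressions are regular maps, and their least nonzero principal angle has a positive, continuous, semialgebraic sine. Łojasiewicz's inequality gives (2).

For (3), let $\xi_n$ be the normal after $n$ steps, and let $s_n$ be the ratio of the second singular value to the first. The steps are bounded, so the angle between $\xi_n$ and $\xi_{n+1}$ is $O(s_n)$. Outside probability $Cf_j(y)e^{-cn}$, Lemma 2.2 gives $|\langle\xi_n,v\rangle|\ge e^{-\gamma n/4}$, and $s_l\le e^{-\gamma l/2}$ for all $l\ge n$. For large $n\le N$ this implies $|\langle\xi,v\rangle|\ge\frac12e^{-\gamma n/4}$, and (3) follows. ∎

Fix a large constant $C_0$. In rank $\ge2$, put $w_k=(\chi_k,\operatorname{sgn}\chi_k)$ for $1\le k\le D$. In rank one, put $w_1=(0,1)$ and $w_2=(0,-1)$. In both cases $\sum_k w_k=0$. Write $O_k=O(m+w_k)$.

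**Proposition 3.3 (no loss).** *If $m_1-m_2\ge C_0$, then generically $i(B_g)$ is at least the average of the $i(O_k)$, up to $o(1)$.*

*Proof.* Suppose the rank is at least $2$. Identify $V_0$ with the orthogonal complement of $R$ in $V$. Since $m_1-m_2$ is large, $B_g$ is $\approx$ a product box. Its sides in $W_0$ are $e^{-(m_1+\chi_k)N}$, and its sides in $W_R$ are $e^{-(m_2\pm1)N}$. For $k<D$ put
$$B_k=O_k+(B_g\cap O_{k+1}),\qquad \varepsilon_k=i(B_k)-i(O_{k+1})-\tfrac kD\big(i(O_k)-i(O_{k+1})\big).$$
The bodies $B_g+O_k$ and $O_{k+1}$ have intersection $\approx B_k$ and sum $\approx B_g+O_{k+1}$. Apply Lemma 3.1(2) to them and sum over $k$:
$$i(B_g)\ge\frac1D\sum_{k=1}^D i(O_k)+\sum_{k<D}\varepsilon_k-o(1).\tag{3.1}$$
It remains to show that $\varepsilon_k\ge-o(1)$ generically. We use a consequence of Cauchy–Schwarz: if an event is substantial, then so is its intersection with a copy that uses the same $z$ and independent group elements.

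*The case $k=D/2$.* Here $B_k\approx O_k+((V\otimes\ell)\cap O_{k+1})$, where $\ell\subset\mathbb R^2$ is the contracted line. Two independent copies of $B_k$ generically have intersection $\approx O_k$ and sum $\approx O_{k+1}$. So the two values of $\varepsilon_k$ have sum at least $-o(1)$. Hence $\{\varepsilon_k<-\epsilon\}$ is negligible. The same argument proves the proposition in rank one.

*The case $k\ne D/2$.* Here $O_k$ and $O_{k+1}$ have the same radius in $W_R$. For a subspace $L\subset W_0$ put
$$e(L)=i(O_{k+1})+\tfrac{\operatorname{codim}L}{D}\big(i(O_k)-i(O_{k+1})\big)-i\big(O_k+(L\cap O_{k+1})\big).$$
Up to $o(1)$, we have $\varepsilon_k=-e(L_k(g))$ and $e(0)=e(W_0)=0$.

For an expression $L$, let $\bar e(L)$ be the supremum of the $a$ for which $\{e(L)>a\}$ is substantial. Let $e^*$ be the supremum of $\bar e$ over all expressions. It is finite by Lemma 3.1(1).

Let $L'$ be an independent copy of $L$. Lemmas 3.1(2) and 3.2(2) give, generically,
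$$e(L)+e(L')\le e(L\cap L')+e(L+L')+o(1).$$
So $2\bar e(L)\le e^*+\bar e(L+L')$, that is,
$$e^*-\bar e(L+L')\le2\big(e^*-\bar e(L)\big).$$
The generic dimension of $L+L'$ exceeds that of $L$, unless $L$ is a constant function of the flags. A constant expression is $\mathbf H$-invariant, hence equal to $0$ or $W_0$. Therefore $D$ doublings turn any nonzero expression into $W_0$, and
$$e^*\le2^D\big(e^*-\bar e(L)\big)$$
for every nonzero expression $L$. This forces $e^*\le0$. ∎

The next three propositions rule out near-equality.

**Proposition 3.4 (absolute gain).** *Suppose the rank is at least $2$ and $m_1-m_2\ge C_0$. Let $b=(b_1,b_2)$ with $0<b_1<D$. There is $\eta>0$, depending only on $M$ and $b_1$, such that for every $h$ the following event is negligible:*
$$i(B_g)\le h+\eta,\qquad i(O(m+w))\ge h+b\cdot w-\eta\quad\text{for all }w\in[-2,2]^2 .$$

*Proof.* Suppose it is substantial. By (3.1) and the bounds $\varepsilon_k\ge-o(1)$, on a substantial subevent we have
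$$i(O_k)=h+b\cdot w_k+O(\eta),\qquad \varepsilon_1=O(\eta).$$
Since $D\ge4$, we have $w_1-w_2=(\gamma,0)$. Put $\delta=e^{-\gamma N}$.

Tile $W$ by boxes comparable to $O_2$, and choose a tile relative to which the event is substantial. Restrict $\lambda$ to this tile, project to $W_0$, and rescale. This gives a probability $\bar\lambda$ on $[0,1]^D$. By Lemma 3.1 and its proof, on a substantial event the image $\bar z$ of $z$ has these properties:

* the $\rho$-ball about $\bar z$ has mass at most $\delta^{-O(\eta)}\rho^{b_1}$, for every $\rho\ge\delta$;
* the $\delta$-cube containing $\bar z$ has mass at least $\delta^{b_1+O(\eta)}$;
* the $\delta$-neighbourhood of $\bar z+L_1(g)$ has mass at least $\delta^{b_1/D+O(\eta)}$.

Let $A$ consist of the cubes containing a point with the first two properties. Then $|A|=\delta^{-b_1+O(\eta)}$, and each $\rho$-ball meets at most $\delta^{-O(\eta)}\rho^{b_1}|A|$ of these cubes.

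For a substantial set of $g$, at least $\delta^{O(\eta)}|A|$ cubes contain a point with all three properties. By the third property, their projection along $L_1(g)$ meets at most $\delta^{-b_1/D-O(\eta)}$ intervals. For small $\eta$, this contradicts (E) and Lemma 3.2(3). ∎

**Proposition 3.5 (relative gain).** *Suppose the rank is at least $2$. Let $m=(s,s)$ with $s\geq C_0$, and let $\rho<2r$. For small $\eta>0$, the following event is negligible:*
$$i(B_g)\le(D+\rho)s+\eta,\qquad i(O(m'))\ge Dm_1'+\rho m_2'-\eta\quad\text{for }\ s-2\le m_2'\le m_1'\le s+C_0 .$$

*Proof.* Suppose it is substantial. Put $\beta=2r-\rho>0$ and
$$d(B)=-\tfrac1N\log\operatorname{vol}B-i(B).$$
Take $2^n$ independent copies of $g$, where $2^n\ge\dim W$. By Hölder's inequality, the event holds for all the copies on a substantial set. We work on that set and omit $o(1)$ terms.

By Lemma 3.1, $d$ decreases when the body grows. Since $\operatorname{vol}B\operatorname{vol}B'\asymp\operatorname{vol}(B\cap B')\operatorname{vol}(B+B')$, we also have
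$$d(B)+d(B')\le d(B\cap B')+d(B+B').$$
Every body below contains a ball of radius $e^{-(s+C_0)N}$. If such a body $B$ also contains the ball of radius $e^{-aN}$ in $W_R$, then it contains a constant multiple of $O(s+C_0,a)$. For $s-2\le a\le s+1$ this gives
$$d(B)\le\beta a+\eta.\tag{3.2}$$

The action of $g$ preserves volume up to $e^{o(N)}$, so $d(B_g)\ge\beta s-\eta$. Let $\Sigma_l$ be a sum of $2^l$ copies of $B_g$.

The intersection of two copies of $B_g$ satisfies (3.2) with $a=s+1$. Hence $d(\Sigma_1)\ge\beta(s-1)-O(\eta)$. The contracted lines in $\mathbb R^2$ are transverse, so for $l\ge1$ the intersection of two copies of $\Sigma_l$ satisfies (3.2) with $a=s-1$. By induction,
$$d(\Sigma_n)\ge\beta(s-1)-O(\eta).$$

Now apply Lemma 2.2 to $W^*$. Generically $B_g$ has diameter $e^{-(s-\chi_1)N}$, and it has that width in the direction of any unit covector chosen independently of $g$. Choose one vector from each copy in turn, maximizing a unit covector that annihilates the earlier choices. These vectors show that $\Sigma_n$ contains a ball of radius $e^{-(s-\chi_1)N}$.

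By (3.2), $d(\Sigma_n)\le\beta(s-\chi_1)+\eta$. Since $\chi_1>1$, this is a contradiction for small $\eta$. ∎

**Proposition 3.6 (gain in rank one).** *Suppose the rank is one. Let $0\le d<2r$ and $\alpha>0$. Assume that $\lambda$ is supported in the unit ball and $|\lambda|\le e^{o(N)}$. Assume also that for each fixed $a>0$, uniformly in unit $\xi\in R^*$ and $q\in\mathbb R^2$,*
$$\lambda\{v:|(\xi\otimes1)v-q|\le e^{-aN}\}\le e^{-\alpha aN+o(N)}.\tag{3.3}$$
*Let $\eta$ be small in terms of $d,r,\alpha$, and let $m_2=1+\eta$ and $m_1\geq m_2+C_0$. Then the following event is negligible:*
$$i(B_g)\le dm_2+\eta,\qquad i(O_1)\ge d(m_2+1)-\eta .$$

*Proof.* Suppose it is substantial. Put $\delta=e^{-(2+\eta)N}$, and write $\lessapprox$ for inequality up to a factor $\delta^{-O(\eta)}$. Proposition 3.3 gives $i(O_2)\le O(\eta)$ on a substantial event, so $|\lambda|\gtrapprox1$.

For an angle $\omega$, let $\pi_\omega:R\otimes\mathbb R^2\to R$ be contraction with $(\cos\omega,\sin\omega)$. For a set of $\omega$ of measure $\gtrapprox1$, the event provides a set $Z_\omega$ such that:

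* $\lambda(Z_\omega)\gtrapprox1$;
* each $\delta$-cube contains mass $\lessapprox\delta^d$ of $Z_\omega$;
* $\pi_\omega Z_\omega$ lies in a union $X_\omega$ of $\lessapprox\delta^{-d/2}$ cubes of side $\delta$.

By Hölder's inequality, $\lambda(Z_{\omega_1}\cap Z_{\omega_2}\cap Z_{\omega_3})\gtrapprox1$ for a set of triples of measure $\gtrapprox1$. We may require their mutual angles to be $\gtrapprox1$. We abbreviate $\omega_i$ to $i$ in subscripts. Fix $\rho=\delta^{a}$ with $0<ra<r-d/2$.

*Step 1: some $X_\omega$ concentrates near a hyperplane.* Fix $\omega_1,\omega_2$ that admit a set of $\omega_3$ of measure $\gtrapprox1$. Put $\phi_i=\delta^{d/2-r}\mathbf 1_{X_i}$. Then $\|\phi_i\|_1\lessapprox1$ and $\|\phi_i\|_2^2\lessapprox\delta^{d/2-r}$.

The map $\pi_3$ is proportional to $\pi_1+s\pi_2$, where $|s|\lessapprox1$ and $s$ ranges over a set of measure $\gtrapprox1$. Each triple intersection meets $\gtrapprox\delta^{-d}$ cubes. So the image of $\phi_1\otimes\phi_2$ under $(x,x')\mapsto x+sx'$ gives mass $\gtrapprox1$ to a set of volume $\lessapprox\delta^{r-d/2}$. By Cauchy–Schwarz and Plancherel, for some $1\le S\lessapprox1$,
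$$\int_{-S}^S\int|\hat\phi_1(\xi)|^2\,|\hat\phi_2(s\xi)|^2\,d\xi\,ds\gtrapprox\delta^{d/2-r}.$$
The frequencies $|\xi|\le1/\rho$ contribute $\lessapprox\rho^{-r}$, which is much smaller. Hence $\int_{-S}^S|\hat\phi_2(s\xi)|^2ds\gtrapprox1$ for some $|\xi|>1/\rho$. Majorizing $\mathbf 1_{[-S,S]}$ by a Fejér kernel, we find that $\phi_2$ gives mass $\gtrapprox1$ to a slab of width $\rho$.

*Step 2: reduction to one slab.* From each $X_\omega$, repeatedly remove the cubes meeting a slab of width $\rho$, as long as some such slab meets at least $\delta^{-d/2+C'\eta}$ of the remaining cubes.

Suppose the remaining cubes carried half of $\lambda(Z_\omega)$ for half of the angles. Step 1 would then apply to them, with constants independent of $C'$. This is impossible for large $C'$.

Only $\lessapprox1$ slabs are removed for each angle. So, after shrinking the sets, we may assume that each $\pi_\omega Z_\omega$ lies in a single slab of width $O(\rho)$.

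*Step 3: contradiction.* Choose a triple as above for these smaller sets. Let $Z$ be the intersection, and let $\xi$ be the unit normal of the slab for $\omega_1$. On $Z$, the function $\xi\pi_1$ is constant up to $O(\rho)$. So each of $\xi\pi_2$ and $\xi\pi_3$ determines $\xi\otimes1$ to precision $\lessapprox\rho$.

Partition $Z$ according to the value of $\xi\pi_2$ at precision $\rho$. Let the $l$-th piece have mass $\lambda_l$, and let its images under $\pi_2,\pi_3$ meet $n_l,n_l'$ cubes. Then
$$\lambda_l\lessapprox\delta^dn_ln_l',\qquad \sum_l n_l\lessapprox\delta^{-d/2},\qquad\sum_l n_l'\lessapprox\delta^{-d/2}.$$
By Cauchy–Schwarz, $\sum_l\sqrt{\lambda_l}\lessapprox1$. By (3.3), $\lambda_l\lessapprox\rho^\alpha$. Hence $1\lessapprox\sum_l\lambda_l\lessapprox\rho^{\alpha/2}$, which is false for small $\eta$. ∎

## 4. Dimension along the walk

We work on $M$, or on a covering space of $M$ to which the action lifts. Charts and cells are lifted.

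Call a probability $\nu$ *regular* if it has the form $\sigma*\nu_0$ and $\int f_j\,d\nu=e^{o(N)}$ for every $j$. Convolution with $\mu^{*n}$ preserves regularity. Bounded elements of $G$ change a regular measure by bounded factors. So in the chart at $y$ we have $\nu\asymp dh\otimes\lambda_y$, for a measure $\lambda_y$ on $W_y$. Define
$$\dim(\nu;m)=\sup\Big\{h:\ \{y:\ \nu(\mathcal C(y;m))>e^{-(3m_1+h)N}\}\text{ is $\nu$-negligible}\Big\}.$$

By (2.2) and Lemma 3.1(1), this quantity is nonnegative and nondecreasing in $m$. It is $D$-Lipschitz in $m_1$ and $2r$-Lipschitz in $m_2$. If the chart at some tame point has substantial mass, then
$$\dim(\nu;m)\le Dm_1+2rm_2.\tag{4.1}$$
On $M$ itself such a chart always exists.

**Proposition 4.1.** *Let $\nu$ be regular and $\nu'=\mu^{*\lfloor N\rfloor}*\nu$. In rank $\ge2$ assume $m_2\ge C_0$. In rank one assume $m_2>1$ and $m_1\ge C_0$. Suppose $\dim(\nu';m)<h$.*

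*Then there are a tame point $y_0$, a restriction $\lambda$ of $\lambda_{y_0}$ to a ball, and a substantial event in the sense of §3, on which*
$$i(B_g)\le h+o(1),\qquad i(O(m'))\ge\dim(\nu;m')-o(1).$$
*The second inequality holds locally uniformly for $m_2'\ge m_2-2$ in rank $\geq2$, and for $m_2'\ge m_2-1$ in rank one.*

*Suppose in addition that the covering is the total space of a local system, with discrete fibres, and that $\nu$ is carried by the nonzero vectors of an expanding subbundle. Then the first inequality improves to $i(B_g)\le h-c$, where $c>0$ depends only on that subbundle.*

*Proof.* Let $H=e^{\epsilon N}$ with $\epsilon$ small, let $Y\subset\{f_1\le H\}$, and put $Y^+=\bigcup_{y\in Y}\mathcal C(y;m)$. Any two finite measures satisfy
$$\int_Y\frac{\nu_2(\mathcal C(y;m))}{\nu_1(\mathcal C(y;m))}\,d\nu_1(y)\le H^C\nu_2(Y^+).\tag{4.2}$$
Indeed, for fixed $y'$, the set of $y\in Y$ with $y'\in\mathcal C(y;m)$ splits by (2.2) into $H^C$ pieces, each contained in the cell of any of its points. Fubini's theorem then gives (4.2).

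Apply (4.2) with $\nu_1=g_*\nu$ and $\nu_2=\nu'$, and average over $g$. Since $\epsilon$ is arbitrary, Markov's inequality shows that, generically for $(y,g)$ with law $\nu\otimes\mu^{*\lfloor N\rfloor}$,
$$\nu'(\mathcal C(gy;m))\le e^{o(N)}\,\nu(g^{-1}\mathcal C(gy;m)).\tag{4.3}$$

Under the additional hypothesis, let $Y=Y_g$ consist of the points $(y',w)$ with
$$f_1(y')\le H,\qquad f_1(g^{-1}y')\le H,\qquad |g^{-1}w|\le e^{-cN}|w| .$$
By (2.6), $gy\in Y_g$ outside a negligible event. The vector $w$ is constant on cells, so for small $\epsilon$ we have $|g^{-1}w|\le|w|$ on $Y_g^+$. But $g^{-1}$ has the same law as $g$. So (2.6), applied this time at the endpoint, gives
$$\mathbb E\,\nu'(Y_g^+)\le Ce^{-cN}\int f_j\,d\nu'.$$
Thus (4.3) holds with $e^{-cN}$ in place of $e^{o(N)}$, for a smaller $c$.

By hypothesis and (4.3), there is a substantial set of pairs $(y,g)$ on which
$$\nu(g^{-1}\mathcal C(gy;m))\ge e^{-(3m_1+h+o(1))N}.$$
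Under the additional hypothesis, $h$ is replaced by $h-c$. We may assume that $y$ and $gy$ are tame on this set, and that $y$ satisfies the bounds defining $\dim(\nu;m')$ for all rational $m'$.

Put $m^-=(m_2/2,m_2/2)$ in rank $\ge2$, and $m^-=(m_1/2,(m_2-1)/2)$ in rank one. Cover the relevant points $y$ by cells $\mathcal C(y_0;m^-)$ centred among them, so that the doubled cells overlap at most $e^{o(N)}$ times. Choose a cell in which our set is substantial relative to the mass of the doubled cell. Let $\lambda$ be the restriction of $\lambda_{y_0}$ to the transversal ball of that doubled cell.

Write $y=\Phi_{y_0}(h_0,z)$. We claim that, generically and up to factors $e^{o(N)}$ in the radii,
$$g^{-1}\mathcal C(gy;m)=\Phi_{y_0}\big(g^{-1}G_{e^{-m_1N}}\,g\,h_0\times(z+B_g)\big).$$

In rank $\ge2$, the point $gy=\Phi_{gy_0}(gh_0g^{-1},gz)$ lies in the chart at $gy_0$, because $m_2\ge C_0$. Apply (2.2) there and pull back by $g$.

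In rank one, use the exact identity $\Phi_y(h',v)=\Phi_{y_0}(h'h_0,z+h_0^{-1}v)$. The box $B_g$ has diameter $e^{-(m_2-1+o(1))N}$, so it fits in the chart. Also $h_0^{-1}B_g\approx B_g$, because $m_1\ge C_0$. This proves the claim.

Conjugation preserves Haar measure, so the right side has $\nu$-mass comparable to $e^{-3m_1N}\lambda(z+B_g)$. With Lemma 3.1(1), this gives the first inequality. The second follows from (2.2), and extends from rational $m'$ by monotonicity and continuity. ∎

For $gy$ in the chart at $y'$, write $\gamma_g$ for parallel transport from $y$ to $gy$, followed by the identification with the fibre at $y'$.

**Proposition 4.2 (small atoms).** *Fix an expanding subbundle of a local system. There are $j$ and $c>0$ such that the following holds for large $n$. Let $f_j(y),f_1(y')\le e^{cn}$. Let $w\ne0$ lie in the subbundle at $y$, and let $w'$ be any vector at $y'$. Then*
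$$\mu^{*n}\{g:\ gy\text{ lies in the chart at }y',\ \gamma_gw=w'\}\le e^{-cn}.$$

*Proof.* Otherwise there is a sequence of examples with $n\to\infty$ in which $f_1(y')$ and all the $f_j(y)$ are $e^{o(n)}$, and the probability is $e^{-o(n)}$.

Fix a large integer $J$ and put $N=(n-1)/J$. On the total space of the local system, consider the regular measures
$$\nu_l=\mu^{*l\lfloor N\rfloor}*\sigma*\delta_{(y,w)},\qquad 0\le l\le J .$$
In the region $m_2\ge C_0$, $m_1-m_2\ge C_0$, Propositions 4.1 and 3.3 give
$$\dim(\nu_{l+1};m)\ge c+\operatorname{avg}_k\dim(\nu_l;m+w_k),$$
with $c$ independent of $J$.

Iterate this inequality along the mean-zero random walk with steps $w_k$. Start it at $m=(2J^{2/3},J^{2/3})$ and stop it when it leaves the region. By Kolmogorov's inequality, it survives $J$ steps with probability at least $1/2$. Dimensions are nonnegative, so $\dim(\nu_J;m)\ge cJ/2$.

On the other hand, $\nu_J$ dominates a constant multiple of $\mu^{*n}*\delta_{(y,w)}$. So it gives substantial mass to the chart at $(y',w')$. The bound (4.1) uses only $f_1(y')=e^{o(N)}$, and it gives $\dim(\nu_J;m)=O(J^{2/3})$. This is a contradiction for large $J$. ∎

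## 5. Initial dimension

Call a sequence of measures $\nu=\sigma*\mu^{*t}*\delta_x$ on $M$ *admissible* if, for every $j$,
$$\frac{t}{N+\log f_j(x)+\log(1/\Delta_{e^{jN}}(x))}\longrightarrow\infty .$$
Admissibility is preserved when $t$ is decreased by $O(N)$, and when $N$ is replaced by $N'\asymp N$.

An admissible measure is a mixture of measures $S_s*\delta_x$, with $s\ge t/2$ outside probability $Ce^{-ct}$. So (2.1) and Lemma 2.3 give
$$\int f_j\,d\nu\le C_j,\qquad \nu\{\Delta_Q<Q^{-C}\}\le C/Q\quad\text{for }2\le Q\le e^{O(N)}.\tag{5.1}$$

**Proposition 5.1.** *Suppose $W\ne0$. There is $\alpha>0$ such that for every admissible $\nu$, every tame $y$, every choice of $\zeta$ and every $\zeta_0\in U_y$,*
$$\nu\{y'\text{ in the chart at }y:\ |\zeta(y')-\zeta_0|\le e^{-N}\}\le e^{-\alpha N}.$$

*Proof.* Call this set $Z$. Let $\beta>0$ be a small constant.

**Case 1: $\mathbf k\ne\mathbb Q$, or the rank is at least $2$.** Put $n=\lfloor\beta N\rfloor$, and write $\nu=\mu^{*n}*\nu^-$ with $\nu^-$ admissible. Take $j,c$ valid in Proposition 4.2 for $U^+$ and for the conjugates $U^\iota$.

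By (5.1), outside a set of $\nu^-$-measure $Ce^{-cn}$, a point $y^-$ satisfies
$$f_j(y^-)\le e^{cn},\qquad \Delta_{e^{C_1n}}(y^-)\ge e^{-N/2}.\tag{5.2}$$
Here $C_1$ is a large constant, and $\beta$ is small in terms of $C_1$. Fix such a point, and put $A=\{g\in\operatorname{supp}\mu^{*n}:gy^-\in Z\}$. It suffices to show that $\mu^{*n}(A)\le e^{-cn}$. Suppose not.

Let $S\subset U_{y^-}$ be the common kernel of the maps $\gamma_g-\gamma_{g'}$, for $g,g'\in A$. Since $\zeta$ is $G$-invariant,
$$|(\gamma_g-\gamma_{g'})\zeta(y^-)|\le2e^{-N}.$$
In the bases of §2.2, the entries of these maps lie in $\mathbf k$ and have bounded denominators. All their conjugates are at most $e^{Cn}$. So every nonzero minor formed from their rows is at least $e^{-Cn}$. By Cramer's rule,
$$\operatorname{dist}(\zeta(y^-),S)\le e^{-N+Cn}.$$
In particular $S\ne0$. The subspace $S$ is defined over $\mathbf k$. There are three possibilities.

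* *$\mathbf k\ne\mathbb Q$.* Take a nonzero $\mathbf k$-rational $w\in S$ and a nontrivial embedding $\iota$. Then $\gamma_gw^\iota\in U^\iota_y$ does not depend on $g\in A$. This contradicts Proposition 4.2.
* *$\mathbf k=\mathbb Q$ and $\dim S\ge2$.* Since $U^+$ has codimension one, $S$ contains a nonzero vector of $U^+$. This again contradicts Proposition 4.2.
* *$\mathbf k=\mathbb Q$ and $\dim S=1$.* By Cramer's rule, $S$ has an integer generator $w$ with $|w^0|\le e^{Cn}$ and $|w^+|\le e^{-N+Cn}$. This contradicts (5.2).

**Case 2: $\mathbf k=\mathbb Q$ and the rank is one.** Choose a basis $e_1,e_2$ of $U_{\mathbb Z}\cap U^+$. Complete it by lifts $v_1,\dots,v_r$ of a fixed basis of the quotient lattice. Each of these covectors has a holonomy in $\mathbb R^2$. Define an $r\times2$ matrix $z$ by
$$\operatorname{hol}v_i=z_{i1}\operatorname{hol}e_1+z_{i2}\operatorname{hol}e_2 .$$
Then $\zeta=\sum_i\xi_i(v_i-z_{i1}e_1-z_{i2}e_2)$ for a constant vector $\xi$ with $|\xi|\asymp1$.

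Use primes for such a basis at $y$, chosen with distortion $e^{o(N)}$. On $Z$, the first column $X$ of $z'$ lies in a slab of width $e^{-N+o(N)}$ and diameter $e^{o(N)}$.

Write $\nu=\mu^{*\lfloor N\rfloor}*\nu^-$. Put $P=e^{\beta N}$ and $H=P^\beta$. By (5.1), outside probability $C/H$, the starting point $y^-$ satisfies $f_1(y^-)\le H$ and $\Delta_{CP}(y^-)\ge P^{-C}$. In a basis of distortion $H^C$, its matrix $z$ therefore satisfies
$$\operatorname{dist}(kz,\mathbb Z^2)\ge P^{-C}\quad\text{for all integer row vectors $k$ with }0<|k|\le P.\tag{5.3}$$
We may condition on $\|g\|=e^s$ with $s\ge N/2$, as the complementary event has probability at most $e^{-cN}$.

Suppose $gy^-\in Z$, and write $\gamma_g^{-1}e_2'=-be_1+ae_2$. Then $X\equiv\pm z\binom ab\pmod{\mathbb Z^r}$. The holonomy $v$ of $-be_1+ae_2$ at $y^-$ satisfies $|gv|\le e^{o(N)}$. So $|a|,|b|\le L:=e^sH^C$, and a given pair $(a,b)$ occurs with probability at most $e^{-s+o(N)}/|v|$.

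The pairs with $|v|\le e^sP^{-1/2}$ have total probability at most $H^CP^{-1/2}$. Every other pair has probability at most $H^CP^{1/2}L^{-2}$.

By (5.3), the normalized exponential sums of $z\binom ab$ over $|a|,|b|\le L$, at frequencies $0<|k|\le P$, are at most $P^C/L\le P^{-r}$. Using the Fejér kernel, each cube of side $1/P$ in the torus receives a proportion $O(P^{-r})$ of the pairs. The slab meets at most $e^{o(N)}P^{r-1}$ such cubes. So the probability that $gy^-\in Z$ is at most $H^CP^{-1/2}\le P^{-1/4}$. ∎

## 6. Full dimension

**Theorem 6.1.** *Every admissible $\nu$ satisfies $\dim(\nu;(1,1))=\dim W$.*

*Proof.* We may assume $W\ne0$. Let $F(m)$ be the infimum of $\dim(\nu;m)$ over all admissible sequences, with $N$ allowed to vary too. The function $F$ is Lipschitz, so it extends to $m_2=0$. It is homogeneous of degree one, by rescaling $N$. By (4.1), $0\le F\le Dm_1+2rm_2$.

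Every admissible measure has the form $\mu^{*\lfloor N\rfloor}*\nu$ with $\nu$ admissible. So for each $\eta>0$ and each $m$ allowed in Proposition 4.1, there is a substantial event on which
$$i(B_g)\le F(m)+\eta,\qquad i(O(m'))\ge F(m')-o(1).\tag{6.1}$$

*Rank one.* Here $F(m)=dm_2$ for some $d\le2r$. In a chart, the section $\zeta$ given by $\xi\in R^*$ is an affine function of $(\xi\otimes1)v$. So Proposition 5.1, with $N$ replaced by $aN-o(N)$, gives (3.3). If $d<2r$, then (6.1) contradicts Proposition 3.6.

*Rank at least two.* We first prove:

> (∗) There are no $m$ with $m_1>m_2>0$ and $b$ with $0<b_1<D$ such that $F(m+w)\ge F(m)+b\cdot w-o(|w|)$ as $w\to0$.

If there were, replace $m$ by a large multiple. By homogeneity, the error becomes arbitrarily small on $[-2,2]^2$, while $m_2$ and $m_1-m_2$ exceed $C_0$. Then (6.1) contradicts Proposition 3.4.

In a chart, $\zeta$ depends only on $pv$. So Proposition 5.1 gives $F(1,0)>0$. For almost every $s\in(0,1)$, the function $F$ is differentiable at $(1,s)$. Euler's identity gives
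$$\partial_1F(1,s)=F(1,s)-s\,\partial_2F(1,s)=F(1,0)+O(s).$$
Taking $s$ small and using (∗), we conclude that $F(1,0)=D$.

Fix $0<b_1<D$. The function $F(m_1,1)-b_1m_1$ now tends to infinity with $m_1$, so it attains a minimum $b_2$ on $[1,\infty)$. By homogeneity, $F(m)\ge b\cdot m$ everywhere, with equality at the minimizing point. By (∗), that point has $m_1=1$. Letting $b_1\to D$ gives
$$F(m)\ge Dm_1+\rho m_2,\qquad\text{where }\rho=F(1,1)-D .$$
If $\rho<2r$, then (6.1) at $m=(C_0,C_0)$ contradicts Proposition 3.5. Hence $F(1,1)=D+2r=\dim W$. ∎

## 7. Proofs of the main theorems

### Proof of Theorem A

Fix $\eta>0$. Call a set $\mathcal B\subset M$ *$N$-small* if its $e^{-N/2}$-neighbourhood has $\mu_M$-measure at most $e^{-\eta N}$.

*Step 1: walks avoid small sets.* We claim that there is $j$ such that, whenever
$$N\ge j,\qquad n\ge j\big(N+\log f_j(x)+\log(1/\Delta_{e^{jN}}(x))\big),$$
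every $N$-small set satisfies
$$(\sigma*\mu^{*n}*\delta_x)(\mathcal B)\le e^{-N/j}.\tag{7.1}$$
Otherwise, counterexamples for $j=1,2,\dots$ give an admissible $\nu$ and a substantial $N$-small set.

By Theorem 6.1, generically $\nu(\mathcal C(y;(1,1)))\le e^{o(N)}\mu_M(\mathcal C(y;(1,1)))$. Cover the tame points of $\mathcal B$ that satisfy this inequality by cells centred among them, with overlap $e^{o(N)}$. These cells lie in the $e^{-N/2}$-neighbourhood of $\mathcal B$. So their union has $\nu$-mass at most $e^{-\eta N+o(N)}$, a contradiction.

Increase $j$ so that Lemma 2.3 also holds with it. Put $f=f_j$ and $Q=e^{jN}$. We may assume that $N$ is large.

*Step 2: circles avoid small sets.* Let $t_0=C_2N$, with $C_2$ large in terms of $j$. Let $t$ be as in the theorem, with $C$ larger still.

By (2.1) and Lemma 2.3, outside a set of $(S_{t-t_0}*\delta_x)$-measure $O(e^{-N})$, we have $f\le e^N$ and $\Delta_Q\ge Q^{-O(1)}$. The estimate (7.1) applies to walks of length comparable to $t_0$ started at such points. The two inequalities in (2.5) now give, for every $N$-small set,
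$$(\sigma*S_t*\delta_x)(\mathcal B)\le Ce^{-N}+Ct_0e^{-N/j}\le Ce^{-N/(2j)}.\tag{7.2}$$

*Step 3: the spectral gap.* Normalize $\|\varphi\|=1$. Put $\ell=N/10$ and
$$\Psi(y)=\int_0^1\varphi(a_\ell u_sy)\,ds .$$
By (D), $\|\Psi\|_2^2\le Ce^{-4\eta N}$ for some $\eta\in(0,1/4)$ depending only on $M$. We use this $\eta$ in Steps 1 and 2. Since $\Psi$ is $Ce^{N/5}$-Lipschitz, Chebyshev's inequality shows that $\mathcal B=\{|\Psi|>e^{-\eta N}\}$ is $N$-small.

For $h\in G_\rho$ with $\rho$ small, we can write $u_sh=bu_{s'}$, where $b=1+O(\rho)$ is lower triangular and $s\mapsto s'$ is $O(\rho)$-close to the identity in $C^1$. Hence $|\Psi(hy)-\Psi(y)|\le C\rho$.

Put $\tau=e^{-\kappa'N}$ with $0<\kappa'<\min(\eta,1/(8j))$. If $|\Psi(y)|>\tau$, then $G_{c\tau}y\subset\mathcal B$. By (7.2) at time $t-\ell$,
$$|\{\theta:|\Psi(a_{t-\ell}r_\theta x)|>\tau\}|\le C\tau^{-3}e^{-N/(2j)}\le C\tau .$$
The same bound holds for the points $a_{t-\ell}u_sx$ with $s\in[0,1]$. Indeed, $a_{t-\ell}u_s$ is a bounded element times $a_{t-\ell}r_{-\arctan s}$, and $\sigma$ absorbs the bounded element.

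Finally, $a_\ell u_sa_{t-\ell}=a_tu_{se^{-2(t-\ell)}}$. Therefore
$$\int_I\varphi(a_tr_\theta x)\,d\theta=\int_I\Psi(a_{t-\ell}r_\theta x)\,d\theta+O(e^{-2(t-\ell)})=O(\tau),$$
and likewise for the horocycle. Since $\tau=Q^{-\kappa'/j}$, the theorem follows. ∎

### Proof of Theorem B

Since $Gx$ is dense in $M$, we have $f(x)<\infty$. If $\mathbf k\ne\mathbb Q$, everything follows at once from Theorem A. So let $\mathbf k=\mathbb Q$.

On a fixed chart, $|w^+(y)|$ is comparable to $|\operatorname{hol}w|$ in rank one, and to $|w\wedge\zeta(y)|$ in higher rank. These are homogeneous polynomial maps of the periods, of degree at most two. They depend linearly and injectively on $w$, so their coefficient norms are bounded below for integer $w\neq0$. At most $Q^C$ vectors contribute to $\Delta_Q$ on the chart. The sublevel estimate for quadratic polynomials therefore gives
$$\mu_M\{y\text{ in the chart}:\Delta_Q(y)<\delta\}\le CQ^C\delta^{1/2}.\tag{7.3}$$

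So $\{\Delta_Q=0\}$ is a proper closed invariant set, and $\Delta_Q(x)>0$ for every $Q$. Theorem A now gives convergence. If $x$ is Diophantine, taking $Q=e^{ct}$ gives an exponential rate.

Conversely, assume an exponential rate. By (7.3), the chart contains a ball of radius $Q^{-C}$ on which $\Delta_Q\ge Q^{-C}$. Testing against a bump function shows that a circle of radius $t=O(\log Q)$ meets this ball. Hence $\Delta_Q(x)\ge ce^{-Ct}Q^{-C}$, and $x$ is Diophantine.

Item (3) follows from (7.3) and the Borel–Cantelli lemma. For item (1), the projection $w\mapsto w^+$ at $x$ has algebraic entries. The relevant integer vectors have $|w|=O(Q)$ and $w^+\ne0$. Liouville's inequality gives $|w^+|\ge cQ^{-A}$. ∎

### Proof of Theorem C

We follow the reduction of Eskin and Masur [EMas]. Let $\Theta(y)$ be the number of oriented saddle connections, or of oriented cylinders, whose holonomy lies in the triangle $\{|v_1|\le v_2\le1\}$.

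For a vector $v$, consider the set of $\theta$ for which $a_tr_\theta v$ lies in this triangle. Its measure is at most $2\arctan e^{-2t}$, with equality if $|v|\le e^t$. It is empty if $|v|>e^t\sqrt{1+e^{-4t}}$. Hence
$$\mathsf N(x,e^t)\le\frac1{2\arctan e^{-2t}}\int_0^{2\pi}\Theta(a_tr_\theta x)\,d\theta\le \mathsf N\big(x,e^t\sqrt{1+e^{-4t}}\big).\tag{7.4}$$
It suffices to show that the integral converges exponentially fast.

By [EMas, §5], $\Theta\le C\,\mathrm{sys}^{-1.1}$, and $\mathrm{sys}^{-\beta}$ has uniformly bounded integrals over these circles for each $\beta<2$. So $\Theta$ is bounded in $L^{3/2}$ of the circles. By Fatou's lemma applied to $\mathrm{sys}^{-\beta}$, it also lies in $L^{3/2}(\mu_M)$. Replacing $\Theta$ by $\Theta_J=\min(\Theta,J)$ therefore changes each integral by $O(J^{-1/2})$.

Next we control the discontinuities of $\Theta$. In a chart centred in $\{f_1\le H\}$, saddle connections and cylinders of length at most $2$ lie in at most $H^C$ homology classes. For the periods $v,v'$ of these classes, consider the quadratic forms
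$$\det(v,v'),\qquad v_1^2-v_2^2,\qquad v_2^2-\text{area},$$
and discard those that vanish identically on the chart.

Away from the zero sets of the remaining forms, $\Theta$ is locally constant. Indeed, short parallel saddle connections remain parallel. So short geodesics keep their combinatorial type, and no saddle connection or cylinder is created or destroyed. Also, no holonomy crosses the boundary of the triangle.

The $\delta$-neighbourhood of a proper quadric has volume $O(\delta)$ in a unit ball. So the set of $y$ for which $\Theta$ is not constant on the $\delta$-ball about $y$ has measure at most $C/H+H^C\delta$. For a suitable $H$, this is $O(\delta^c)$.

Now put
$$\varphi^+(y)=\sup_{y'}\Big(\Theta_J(y')-\tfrac J\delta d(y,y')\Big),\qquad\varphi^-(y)=\inf_{y'}\Big(\Theta_J(y')+\tfrac J\delta d(y,y')\Big).$$
These satisfy $\varphi^-\le\Theta_J\le\varphi^+$, $\|\varphi^\pm\|\le2J/\delta$ and $\int(\varphi^+-\varphi^-)\,d\mu_M\le CJ\delta^c$. Theorem B gives
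$$\frac1{2\pi}\int_0^{2\pi}\Theta(a_tr_\theta x)\,d\theta=\int\Theta\,d\mu_M+O\big(J^{-1/2}+J\delta^c+J\delta^{-1}e^{-\kappa t}\big).$$
Take $\delta=e^{-\kappa t/2}$, and let $J$ be a small power of $e^t$. Then (7.4) gives the asserted estimate, with leading constant $\pi\int\Theta\,d\mu_M$. This constant is positive by [Mas].

Finally, consider a rational polygon with algebraic side ratios. After a similarity its vertices are algebraic. So its unfolding, with all vertices marked, has algebraic periods, and is Diophantine by Theorem B. Outside finitely many directions, the dihedral group of the unfolding acts freely on oriented saddle connections and cylinders. The billiard counts therefore equal the surface counts divided by the order of that group, up to $O(1)$. By the law of sines, every rational triangle has algebraic side ratios. ∎
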